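\documentclass[twocolumn,aps]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\lat}[1]{\langle #1\rangle_{\rm lat}}
\newcommand{\Ch}{\mathsf{T}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{Optimality of stripes and the critical law for their width in the two-dimensional Dipolar Frustrated Ising Ferromagnet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We minimize the mean-field free energy of the dipolar frustrated Ising ferromagnet near the Curie temperature $T_c$ over all two-dimensional profiles, with no stripe ansatz. In the continuum we prove that straight periodic stripes are the exact and only optimal states, in a temperature interval independent of the system size. The proof holds in every dimension and covers the Coulomb, diffuse Ohta--Kawasaki and Swift--Hohenberg models. On the square lattice, stripes are optimal up to errors exponentially small in the ratio of exchange to dipolar coupling. Their width approaches its critical value with exponent exactly $2$ and an explicit amplitude. We also prove that the lattice ground state is striped for an unbounded sequence of couplings.
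\end{abstract}
\maketitle

{\it Introduction.}--- Stripes are observed in perpendicularly magnetized ultrathin films, but in the theory of the Dipolar Frustrated Ising Ferromagnet (DFIF) they are usually assumed. Periodic order has been proved for one-dimensional profiles~\cite{GLL}. In higher dimensions it has been proved for interactions decaying faster than the dipolar one~\cite{GS}, including anisotropic models with thin diffuse walls~\cite{DKR}. For the DFIF at $T=0$, stripes are known to be optimal among states with straight walls~\cite{FG}. Recently, Reggiani proved that stripes minimize the isotropic {\it sharp-interface} Ohta--Kawasaki and Yukawa energies~\cite{R1,R2}. None of these multidimensional results applies near $T_c$, where walls are as wide as domains.

Vindigni {\it et al.}~\cite{V} studied this regime in the Mean-Field (MF) approximation. They imposed straight stripes of integer width and found numerically that $h^*(T)-h^*(T_c)\sim(T_c-T)^\lambda$, with fitted exponents $1.9$ and $2.0$. This supported an argument of Ref.~\cite{Portmann}, and a truncated Fourier expansion later gave the same behavior~\cite{Cannas}. Such calculations do not exclude that a bent, defective or truly two-dimensional pattern has lower free energy. Even among straight stripes, mixed widths can be preferred~\cite{Pighin}.

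We remove the ansatz and obtain three results.
$1)$~Near $T_c$, stripes are the exact global minimizers for a class of isotropic MF functionals that includes the dipolar one. To our knowledge this was open even for the Swift--Hohenberg energy.
$2)$~For the lattice model of Ref.~\cite{V}, every global minimizer near $T_c$ consists of stripes over exponentially large regions, and $\lambda=2$ with an explicit amplitude.
$3)$~At $T=0$ the lattice DFIF has exactly striped ground states of every sufficiently large width. Only this last result relies on Ref.~\cite{R1}.

{\it The model.}--- On a periodic $L\times L$ square lattice,
$\mathcal H=-J\sum_{\rm bonds}\sigma_i\sigma_j+\frac g2\sum_{i\ne j}\sigma_i\sigma_j/r_{ij}^3$,
with periodic images included. We set $k_B=1$ and take $\delta=J/g$ large. Up to a constant, the MF free energy per spin of an arbitrary profile $m_i\in[-1,1]$ is
\begin{gather*}
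F[m]=\frac12\sum_p\varepsilon(p)|\hat m_p|^2+T\sum_{j\ge1}\frac{\lat{m^{2j}}}{2j(2j-1)},\\
\varepsilon(p)=-2J(\cos p_1+\cos p_2)-2\pi g|p|+gA(p).
\end{gather*}
Here $\lat{\cdot}$ is the average over sites. By Ewald summation, $A$ is analytic on the Brillouin zone and has the symmetry of the square.

On $0<q\le1$ we have $\partial_q^2\varepsilon(q,0)\ge J$. Let $q_c$ be the minimum point there, and define
\begin{gather*}
T_c=-\varepsilon(q_c,0),\qquad K=\tfrac12q_c^2\,\partial_q^2\varepsilon(q_c,0),\\
h_c=\pi/q_c,\qquad t=(T_c-T)/K .
\end{gather*}
Up to factors $1+O(1/\delta)$, $h_c=\delta$, $T_c=4J$ and $K=\pi^2J/\delta^2$.

Let $\zeta$ be a smooth step from $1$ on $[0,\frac12]$ to $0$ on $[1,\infty)$. With $\zeta=\zeta(q_cp)$ and a small constant $c_0$, put
\begin{equation}\label{omlat}
\omega(p)=\zeta\,\frac{\varepsilon(q_cp,0)+T_c}{K}+(1-\zeta)c_0(p-1)^2 .
\end{equation}
Then, on the whole zone and for some $c>0$,
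\begin{equation}\label{aniso}
\varepsilon(p)+T_c\ge K\omega(|p|/q_c)+cJp_1^2p_2^2 .
\end{equation}
For $|p|\ge1$ this holds because the left side is at least a fixed multiple of $J$. For $|p|\le1$, note that $-2\cos\sqrt s$ has second derivative below $-1/7$ on $[0,1]$. Exchange thus contributes at least $Jp_1^2p_2^2/7$ to $\varepsilon(p)-\varepsilon(|p|,0)$. The dipolar contribution is smooth in $(p_1^2,p_2^2)$ and vanishes on both axes, so it is $O(gp_1^2p_2^2)$. This proves (\ref{aniso}) and identifies $T_c$ as the MF transition temperature.

Set $m_i=m_0u(q_ci)$ with $m_0^2=3(T_c-T)/T$. Then $F/[m_0^2(T_c-T)]$ is a lattice version of
\begin{gather}
E[u]=\frac1{2t}\sum_p\omega(|p|)|\hat u_p|^2+\av{W(u)},\label{E}\\
W(u)=-\frac{u^2}2+\frac{u^4}4+\sum_{j\ge3}c_jt^{j-2}u^{2j},\quad 0\le c_j\le1.\nonumber
\end{gather}
We study (\ref{E}) on any flat $d$-dimensional torus, with $\av{\cdot}$ the spatial average and $\|f\|^2=\av{f^2}$. We assume only that $\omega$ is $C^4$ on $[\frac12,\infty)$ and
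\begin{equation}\label{hyp}
\begin{gathered}
\omega(p)\ge c_0(p-1)^2,\quad\omega(1)=0,\quad\omega''(1)=2,\\
|\omega^{(j)}(p)|\le C_0p^4\quad(p\ge\tfrac12,\ 0\le j\le4).
\end{gathered}
\end{equation}
The symbol (\ref{omlat}) satisfies this uniformly in $\delta$. Other examples follow, with $\kappa=\omega'(3)/[6\,\omega(3)^2]$:
\begin{center}
\begin{tabular}{lcc}
model & $\omega(p)$ & $\kappa$\\ \hline
dipolar film & $(p-1)^2$ & $1/24$\\
Coulomb film & $(p^2+2/p-3)/3$ & $13/200$\\
Ohta--Kawasaki & $(p-1/p)^2/4$ & $5/64$\\
Swift--Hohenberg & $(p^2-1)^2/4$ & $1/64$
\end{tabular}
\end{center}
Positive constants $c,C$ depend only on $d,c_0,C_0$ and may change from line to line.

{\it The stripe width.}--- We first construct the candidate $u_*(kx_1)$, where $u_*(\theta)=\sum_{n\ \rm odd}a_n\cos n\theta$ and $a=a_1$. Write $[\cdot]_n$ for the $n$th cosine coefficient. Stationarity in the profile and in $k$ means
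\begin{equation}\label{EL}
\begin{gathered}
\omega(nk)a_n+t[W'(u_*)]_n=0,\\
\textstyle\sum_n n\,\omega'(nk)a_n^2=0 .
\end{gathered}
\end{equation}
For $f=\sqrt t\,u_*$, the equations with $n\ge3$ read
\[
f_n=-\frac{[f^3+\sum_{j\ge3}2jc_jf^{2j-1}]_n}{\omega(nk)-t}.
\]
Fix $a\in[1,2]$ and $|k-1|\le\frac1{10}$, and use the Banach algebra norm $\sum|f_n|(b/\sqrt t)^n$. For a small constant $b$ and $t\le b^2$, the right side is a contraction of the ball of radius $b$. Its fixed point is continuous in $(a,k)$ and satisfies
\begin{equation}\label{decay}
|a_n|\le(Ct)^{(n-1)/2}\qquad(n\ge3).
\end{equation}
Hence $a_3=-ta^3/[4\omega(3k)]+O(t^2)$. With $k=1-\kappa' t^2$ and $\kappa'$ bounded, the two remaining equations become
\[
\tfrac34a^3-a=O(t),\qquad
2\kappa'a^2-\frac{3\omega'(3)a^6}{16\,\omega(3)^2}=O(t).
\]
The Poincar\'e--Miranda theorem on $[1,2]\times[-C,C]$ gives a solution, and
\begin{equation}\label{k}
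a^2=\tfrac43+O(t),\qquad k=1-\kappa t^2+O(t^3).
\end{equation}
Let $e_*$ be its energy. The shift of $k$ by the third harmonic is a classical mechanism~\cite{PM,Portmann}. The new statement is that no other pattern does better.

{\bf Theorem 1.} {\it Assume (\ref{hyp}). There is $t_0(d,c_0,C_0)>0$ such that, for $0<t\le t_0$, every real function $u$ on every torus satisfies $E[u]\ge e_*$. Equality holds if and only if $u(x)=u_*(k\,e\cdot x+\varphi)$ for a unit vector $e$ and a phase $\varphi$.}

Thus stripes are the only minimizers on any torus that accommodates them, and $e_*$ is the minimum in the thermodynamic limit.

For a general lattice profile we define the width as $h^*=\pi/\bar q$. Here $\bar q$ is the mean of $|p|$ over $|p|\le\frac32q_c$, weighted by the structure factor $|\hat m_p|^2$.

{\bf Theorem 2.} {\it There are $\delta_0,t_0,\gamma>0$ with the following property. Let $\delta\ge\delta_0$, $0<t\le t_0$ and $\eta=t^{\gamma\delta}$, and construct $u_*$ and $k$ from (\ref{omlat}). For all sufficiently large odd $L$, every global minimizer of $F$ satisfies:

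(a) On all but a fraction $\eta$ of the lattice squares of side $\lfloor1/\eta\rfloor$,
\[
|m_i-m_0u_*(q_ck\,e\cdot i+\varphi)|\le\eta
\]
at every site. The lattice axis $e$ and the phase $\varphi$ may depend on the square.

(b) $h^*(T)=(h_c/k)[1+O(\eta)]$.}

By (\ref{k}), $h^*=h_c[1+\kappa t^2+O(t^3)]$. Since $\kappa=\frac1{24}+O(1/\delta)$ for (\ref{omlat}), this gives
\begin{equation}\label{law}
h^*-h_c=\frac{2\delta^5}{3\pi^4}\Big(\frac{T_c-T}{T_c}\Big)^{2}\big[1+O(t+\delta^{-1})\big].
\end{equation}
Because $t_0$ is independent of $\delta$, the theorem follows the width over a number of lattice spacings proportional to $\delta$. The law (\ref{law}) also holds all the way to $T_c$, which is impossible for a width restricted to integers.

{\it The magnetization profile.}--- From now on lengths are rescaled so that the optimal wave number is $1$. With the Chebyshev polynomials $\Ch_n$, define
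\[
\Phi(s)=as+\Psi(s),\qquad\Psi(s)=\sum_{n\ge3}a_n\Ch_n(s),
\]
so that $u_*(\theta)=\Phi(\cos\theta)$. By (\ref{decay}), the functions $\Phi$, $W(\Phi)$ and $W'(\Phi)$ are analytic and $O(t^{-2})$ in a disc $|s|\le c/\sqrt t$.

We will write an arbitrary profile as $\Phi(v)$ plus a remainder and show that the energy forces $v$ to be a plane wave. Call a real periodic $v$ {\it admissible} if its spectrum lies in $|p|\le2$ and $|v|\le C_1M$. Here $10\le M\le M_1$, and $C_1\ge1$ and $M_1$ are fixed below. Constants $B$ may depend on $M_1$, whereas $c$ and $C$ do not. We take $t$ small depending on $M_1$.

Let $H$ be the Hessian of $v$, let $\nu=\nabla v/|\nabla v|$ (zero at critical points), and let $H_\perp$ be the block of $H$ orthogonal to $\nu$. The following defects vanish for $v=\cos(e\cdot x+\varphi)$:
\begin{gather*}
R=\Delta v+v,\qquad P=|\nabla v|^2+v^2-1,\\
X=\Delta v\,\nabla v-H\nabla v=R\nabla v-\tfrac12\nabla P,\\
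Z=|\nabla v|^2|H_\perp|^2,\qquad\D=\|R\|^2+\|P\|^2+\av Z .
\end{gather*}
Quantities like $P$ are familiar from gradient bounds~\cite{Modica}, and divergence identities for a field built from the competitor are also used in Ref.~\cite{R2}. Bernstein's inequality gives $|\nabla v|+|H|\le CM$ and $\|\nabla P\|+\|X\|+\|\dv X\|\le B\sqrt\D$.

We need two identities. First, Chebyshev's differential equation gives
\[
D_n:=(\Delta+n^2)\Ch_n(v)=\Ch_n''(v)P+\Ch_n'(v)R .
\]
Thus $\|D_n\|\le B^n(\|P\|+\|R\|)$ and $\|D_3\|\le CM(\|P\|+M\|R\|)$. If $f$ has spectrum in $|p|\le2$, we can invert $\Delta+n^2$ on $f$ and obtain
\begin{equation}\label{orth}
|\av{f\,\Ch_n(v)}|\le\|f\|\,\|D_n\|\qquad(n\ge3).
\end{equation}

Second, $\dv X=(\Delta v)^2-|H|^2$. Writing $H$ in a frame that contains $\nu$ gives
\[
|\nabla v|^2\dv X-2X\cdot H\nabla v=(X\cdot\nu)^2-Z .
\]
Since $2H\nabla v=\nabla P-2v\nabla v$, this is equivalent to
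\begin{multline}\label{key}
(1-v^2)\dv X+2vX\cdot\nabla v\\
=X\cdot\nabla P-P\dv X+(X\cdot\nu)^2-Z .
\end{multline}
The left side is linear in the defects and the right side is quadratic. This is what prevents bent stripes from gaining energy at first order.

Introduce the moments
\begin{gather*}
V_j=\av{v^{2j}},\qquad P_j=\av{v^{2j}P},\\
R_j=\av{v^{2j-1}R},\qquad X_j=\av{v^{2j-1}X\cdot\nabla v}.
\end{gather*}
For $j\ge1$, integration by parts and $|\nabla v|^2=1-v^2+P$ give
\begin{align}
R_j={}&2jV_j-(2j-1)(V_{j-1}+P_{j-1}),\label{Rj}\\
X_j={}&R_j-R_{j+1}+(j-\tfrac12)P_{j-1}-jP_j\nonumber\\
&+(j-\tfrac12)\av{v^{2j-2}P^2}+\tfrac32\av{v^{2j-1}RP}.\label{Xj}
\end{align}

{\bf Lemma 1.} {\it Let $G(s)=s^4-\frac32s^2+\frac38$. For admissible $v$,}
\[
\av{G(v)}\ge\tfrac14\|P\|^2+\tfrac3{16}\av Z-CM^2\|R\|^2 .
\]

{\it Proof.} Use (\ref{Rj}) to eliminate $P_0$ and $P_1$ from (\ref{Xj}) with $j=1$:
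\[
X_1=-\tfrac43\av{G(v)}-\tfrac16\av{R\,\Ch_3(v)}+\tfrac12\|P\|^2+\tfrac32\av{vRP}.
\]
Averaging (\ref{key}) and inserting $\nabla P=2(R\nabla v-X)$ gives
\begin{align*}
-4X_1&=\av{Z+4|X|^2-(X\cdot\nu)^2-4RX\cdot\nabla v}\\
&\ge\av{Z-\tfrac43R^2|\nabla v|^2}.
\end{align*}
By (\ref{orth}), $|\av{R\,\Ch_3(v)}|+|\av{vRP}|\le CM\|R\|(\|P\|+M\|R\|)$. Solving for $\av{G(v)}$ and using Young's inequality proves the claim. $\square$

We say that a functional $Y(v)$ is {\it affine within $b$} if
\[
\big|Y(v)-\alpha_0-\alpha_1\av{v^2}-\alpha_2\av{|\nabla v|^2}\big|\le b\,\D
\]
for all admissible $v$, with numbers $|\alpha_i|\le b$ independent of $v$ and of the torus.

{\bf Lemma 2.} {\it There is $B_0=B_0(M_1)$ such that, if $f$ is even, analytic and bounded by $b$ in $|s|\le B_0$, then $\av{f(v)}$ and $\av{f(v)P}$ are affine within $Bb$.}

{\it Proof.} Multiply (\ref{key}) by $v^{2j}$, $j\ge0$, and average:
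\[
(2j+4)X_{j+1}-2jX_j=O(B^{j+1}\D).
\]
The second term is absent for $j=0$, so $|X_j|\le B^j\D$ for all $j\ge1$. Next, $s^{2j-1}$ is a convex combination of $\Ch_1,\Ch_3,\dots,\Ch_{2j-1}$, and $R_1=\av{v^2}-\av{|\nabla v|^2}$. By (\ref{orth}), $R_j$ is therefore affine within $B^j$. The moments $P_0$ and $V_0$ are exactly affine. Induction in (\ref{Xj}) and then in (\ref{Rj}) shows that $P_j$ and $V_j$ are affine within $B^{j+1}$. Now sum the Taylor series of $f$, taking $B_0^2\ge2B$ and $B_0>C_1M_1$. $\square$

{\it The optimality of stripes.}--- We now prove Theorem~1. On $[0,\frac34]$ we may lower $\omega$ by interpolating smoothly to the constant $c_0/16$ on $[0,\frac12]$. This preserves (\ref{hyp}) with new constants and leaves $u_*$ and $e_*$ unchanged. The first two derivatives of $\Omega(s)=\omega(k\sqrt s)$ are then bounded by $C(1+s)^2$.

Put $\omega_n=\Omega(n^2)$ and $\Lambda(s)=\omega_1+\Omega'(1)(s-1)$. By (\ref{k}), $\omega_1=O(t^4)$ and $\Omega'(1)=O(t^2)$. Taylor's theorem near $s=1$ and (\ref{hyp}) elsewhere give
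\begin{equation}\label{tangent}
\Omega(s)-\Lambda(s)\ge c(\sqrt s-1)^2 .
\end{equation}
Below, $\Omega$ and $\Lambda$ act as functions of $-\Delta$, and $\Phi,\Psi,\Ch_n$ are evaluated at $v$.

Let $E[u]<\infty$ and let $v$ be any admissible function. Define
\[
z=u-\Phi,\qquad y=av+z,\qquad Q=\sum_p(|p|-1)^2|\hat y_p|^2 .
\]
By (\ref{EL}) and analytic continuation, $tW'(\Phi)=-\sum_n\omega_na_n\Ch_n$. Expanding $u=y+\Psi$ then gives the exact decomposition
\[
E[u]=\frac{\av{y(\Omega-\Lambda)y}}{2t}+E_0+E_1+E_2,
\]
where
\begin{align*}
tE_0&=\tfrac{a^2}2\av{v\Lambda v}+a\av{v\Omega\Psi}+\tfrac12\av{\Psi\Omega\Psi}+t\av{W(\Phi)},\\
tE_1&=\sum_{n\ge3}a_n\av{z(\Omega-\omega_n)\Ch_n}-a\Omega'(1)\av{Rz}+\tfrac12\av{z\Lambda z},\\
E_2&=\av{W(u)-W(\Phi)-W'(\Phi)z}.
\end{align*}

(i) {\it Terms containing $z$.} The higher powers in $W$ are convex, and $6\Phi^2z^2+4\Phi z^3+z^4\ge z^4/3$. Hence, pointwise,
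\begin{equation}\label{convex}
W(u)\ge W(\Phi)+W'(\Phi)z-\tfrac12z^2+\tfrac1{12}z^4 .
\end{equation}
This bounds $E_2$. Next, (\ref{decay}) gives
\[
S:=\frac1t\sum_{n\ge3}n^4|a_n|\,\|D_n\|\le CM(\|P\|+M\|R\|),
\]
since the terms with $n\ge5$ sum to at most $Bt(\|P\|+\|R\|)$. The spectrum of $\Ch_n$ lies in $|p|\le2n$, so $\|(\Omega-\omega_n)\Ch_n\|\le Cn^4\|D_n\|$. Also $\|\nabla z\|\le\|z\|+\sqrt Q+a\|R\|$. Therefore
\[
|E_1|\le C\|z\|S+Ct(\|R\|^2+\|z\|^2+Q).
\]

(ii) {\it The four terms of $E_0$.} The first is exactly affine.

In the second, split $\Omega=\omega_1+(\Omega-\omega_1)$. The first part is affine within $Bt$ by Lemma~2. The other is at most $C\|R\|S$ in modulus, by (\ref{orth}) and $\|(\Omega-\omega_1)v\|\le C\|R\|$.

In the third, consider $\av{\Ch_n\Omega\Ch_l}$. Replace $\Omega$ by its linear interpolant at $n^2$ and $l^2$ (its tangent if $n=l$). On the relevant spectrum the error in the symbol is at most $C(n+l)^4|s-n^2||s-l^2|$. It thus contributes at most $C(n+l)^4\|D_n\|\|D_l\|$. What remains is a combination of $\av{\Ch_n\Ch_l}$ and $\av{\Ch_n'\Ch_l'(1-v^2+P)}$, which is affine within $B^{n+l}$. Summing with the weights $a_na_l/2t$, $n,l\ge3$, shows that the third term is affine within $Bt$.

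In the fourth, $W(\Phi(s))=\frac49G(s)-\frac16+O(Bt)$ for $|s|\le B_0$, and Lemma~2 applies to the remainder. Altogether,
\[
\big|E_0-\mathcal A(v)-\tfrac49\av{G(v)}\big|\le C\|R\|S+Bt\D,
\]
where $\mathcal A(v)=\alpha_0+\alpha_1\av{v^2}+\alpha_2\av{|\nabla v|^2}$.

(iii) {\it The affine part equals $e_*$.} Take $z=0$ and $v=(1+\xi)\cos[(1+\xi')x_1]$ on a matching torus. Then $\D$, $\|R\|S$, $\av{G(v)}$ and $\av{y(\Omega-\Lambda)y}$ are of second order in $(\xi,\xi')$. So $\mathcal A(v)$ agrees with $E[\Phi(v)]$ to first order. By (\ref{EL}), the latter is stationary at $\xi=\xi'=0$, with value $e_*$. Hence $\alpha_1=\alpha_2=0$ and $\alpha_0=e_*$.

Combining (i)--(iii) with (\ref{tangent}), Lemma~1 and Young's inequality, we find for every admissible $v$
\begin{multline}\label{pre}
E[u]-e_*\ge c\big(Q/t+\D+\|z\|^2+\av{z^4}\big)\\
-CM^2(\|R\|^2+\|z\|^2).
\end{multline}

(iv) {\it The choice of $v$ and $M$.} Let $0\le\chi\le1$ be a smooth radial Fourier multiplier, equal to $1$ for $|p|\le\frac32$ and to $0$ for $|p|\ge2$. Put
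\[
r=u\,\mathbf 1_{|u|>M},\qquad av=\chi(u-r).
\]
The kernel of $\chi$ decays rapidly, so $v$ is admissible with $C_1$ depending only on $\chi$. We have $av=\chi y+\chi\Psi-\chi r$, and $\|\chi\Psi\|\le tS$ by (\ref{orth}). Moreover $\|(1-\chi)y\|\le2\sqrt Q$ and $\|(\Delta+1)\chi y\|\le3\sqrt Q$. It follows that
\[
\|R\|^2+\|z\|^2\le C(Q+\|r\|^2)+Bt^2\D .
\]

By Fubini's theorem,
$\int_{10}^{M_1}M\|r\|^2dM\le\frac12\av{u^4\mathbf 1_{|u|>10}}$.
We can therefore choose $M\in[10,M_1]$ such that
\[
M^2\|r\|^2\le\frac{\av{u^4\mathbf 1_{|u|>10}}}{\ln(M_1/10)} .
\]
Now $|u|\le|z|+2|v|+1$. Where $|u|>10$, either $|z|\ge|u|/2$ or $|v|\ge|u|/5\ge2$, and in the second case $P\ge\frac34v^2$. Hence $u^4\mathbf 1_{|u|>10}\le C(z^4+P^2)$.

The subtracted term in (\ref{pre}) is consequently at most
\[
BQ+Bt^2\D+\frac{C(\D+\av{z^4})}{\ln(M_1/10)} .
\]
Fix first $M_1$ large and then $t_0$ small. This term is absorbed, leaving
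\begin{equation}\label{stab}
E[u]\ge e_*+c\big(\D+\|u-\Phi(v)\|^2\big).
\end{equation}

If $E[u]=e_*$, then $u=\Phi(v)$ and $R=P=Z=0$. In particular $v$ is not constant and $X=0$. On a ball where $\nabla v\ne0$ we get $H=-v\,\nu\otimes\nu$. There $\arccos v$ has unit gradient and zero Hessian. By analyticity $v=\cos(e\cdot x+\varphi)$ everywhere. This proves Theorem~1. $\square$

{\it The lattice.}--- We turn to Theorem~2. In the present units the Brillouin zone has half-width $h_c/k\approx\delta$. As $L$ is odd, each lattice function has a unique trigonometric interpolant with spectrum in the open zone, and the two have the same mean square. We write $\epsilon$ for bounds of the form $t^{c\delta}$, where $c$ may decrease from line to line. For large $\delta_0$ these absorb fixed powers of $\delta$ and $1/t$, such as $\|u\|\le1/m_0\le C\delta/\sqrt t$.

By (\ref{aniso}), the quadratic part of the rescaled $F$ is at least that of $E$ plus $c\delta^{-2}\|\partial_1\partial_2u\|^2$. The preceding proof then needs two changes.

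First, we apply (\ref{convex}) at the lattice sites. By Cauchy's estimate in $|s|\le c/\sqrt t$, the functions $\Phi$, $W(\Phi)$ and $W'(\Phi)$ differ by at most $\epsilon$ from polynomials in $v$ of degree $\le\delta/10$. These polynomials have spectrum in $|p|\le\delta/5$. After this replacement, $W(\Phi)+W'(\Phi)z-\frac12z^2$ contains no nonzero reciprocal lattice vector. Its lattice and continuum averages thus agree within $\epsilon$, and the same holds for $z^2$. The term $\lat{z^4}$ is kept as it is.

Second, in (iv) we define $r$ on the sites and then interpolate. The function $v$ is still admissible, because the Riemann sums of the modulus of the kernel of $\chi$ are uniformly bounded. The choice of $M$ now involves $\lat{z^4+P^2}$, and $\lat{P^2}=\|P\|^2$ since $P^2$ has spectrum in $|p|\le8$. We obtain
\[
\frac{F[m]}{m_0^2(T_c-T)}\ge e_*-\epsilon+c\Big(\D+\|z\|^2+\frac{\|\partial_1\partial_2u\|^2}{\delta^2}\Big).
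\]

For an upper bound, truncate $u_*$ at $n\le\delta/10$ and sample it along an axis at the nearest allowed wave number. For these harmonics $\zeta=1$ in (\ref{omlat}). Averaging over the phase shows that the minimum is at most $e_*+\epsilon+o(1)$ as $L\to\infty$. Hence every minimizer has $\D+\|z\|^2+\|\partial_1\partial_2u\|^2\le\epsilon$.

By (\ref{orth}), the part of $u$ with $|p|\le2$ differs from $av$ by at most $\epsilon$ in norm. Furthermore $\sum_p(|p|^2-1)^2|\hat v_p|^2=\|R\|^2\le\epsilon$ and $2\av{v^2}=1+P_0+R_1=1+O(\epsilon)$. The mean wave number is therefore $1+O(\epsilon)$, which is (b). We also get $\|\partial_1\partial_2v\|^2\le\epsilon$.

For (a), fix the current $\epsilon$ and let $\rho=\epsilon^{-1/20}$. The functions $R$, $P$, $\partial_1\partial_2v$ and their gradients are band-limited. By the Sobolev and Bernstein inequalities, their suprema over unit squares have mean square $O(\epsilon)$. By Markov's inequality, these functions and the site values of $z$ stay below $\epsilon^{1/4}$ on all but a fraction $C\rho^2\delta^2\epsilon^{1/2}$ of the squares of side $\rho$.

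On such a square, $w=\partial_1v$ satisfies $\partial_2w=O(\epsilon^{1/4})$ and
\[
\partial_1^2w+w=\partial_1R-\partial_1\partial_2^2v=O(\epsilon^{1/4}).
\]
The same holds with the axes exchanged. Integrating, and using $R$ to fix the additive constant, we find
\[
v=A_1\cos\theta_1+A_2\cos\theta_2,\qquad\theta_j=x_j+\varphi_j,
\]
up to $O(\rho^2\epsilon^{1/4})$ in the $C^1$ norm. To this accuracy,
\[
0=P=A_1^2+A_2^2-1+2A_1A_2\cos\theta_1\cos\theta_2 .
\]
So one amplitude has modulus $1$ and the other vanishes, to the same accuracy. Since $u=\Phi(v)+z$, (a) follows for small enough $\gamma$. $\square$

{\it The ground state.}--- At $T=0$ the walls are sharp and no MF approximation is needed. Define
\begin{gather*}
j_\lambda(h)=\frac{\sinh\lambda h-\lambda h}{\lambda^3(1+\cosh\lambda h)},\qquad
d\mu=\frac{\lambda^3b(\lambda)\,d\lambda}{\cosh\lambda-1},\\
b(\lambda)=2\sum_{l\in\mathbb Z}(\lambda^2-4\pi^2l^2)_+^{1/2},\qquad
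\delta_h=\frac12\int_0^\infty j_\lambda(h)\,d\mu .
\end{gather*}
The density of $\mu$ is $4\lambda^2+O(\lambda^4)$ and decays exponentially. Also, $\lambda^3j_\lambda(h)$ is an increasing function of $\lambda h$ that tends to $1$ exponentially. Hence $\delta_h$ increases and $\delta_h=2\ln h+O(1)$.

{\bf Theorem 3.} {\it Let $h$ be a sufficiently large integer. If $\delta=\delta_h$ and $2h$ divides $L$, the ground states of $\mathcal H$ are exactly the horizontal and vertical stripes of width $h$. If $\delta_h<\delta<\delta_{h+1}$ and $2h(h+1)$ divides $L$, the wall length per site $\ell$ of every ground state satisfies $h\le1/\ell\le h+1$.}

The exponential growth of the width with $\delta$, derived for stripes in Ref.~\cite{MacIsaac}, thus holds for the true ground state.

{\it Proof.} We use the periodic comparison theorem of Ref.~\cite{R1}. Let $\lambda>0$ and $L/2h\in\mathbb N$. It states that, among functions $U=\pm1$ on the square torus with finite wall length per area $\ell(U)$, the quantity
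\[
2j_\lambda(h)\,\ell(U)+\av{U(\lambda^2-\Delta)^{-1}U}
\]
is minimized exactly by straight stripes of width $h$. Integrating over $\mu$, the same is true of
\[
\mathcal E(U)=4\delta_h\ell(U)+\av{U\,\Gamma*U},
\]
where $\Gamma(x)=\frac1{2\pi}\int K_0(\lambda|x|)\,d\mu$ and $K_0$ is the modified Bessel function. The kernel $\Gamma$ is integrable and equals $|x|^{-3}+O(|x|^{-5})$.

Extend a spin configuration to a function $U$ constant on unit cells. Cells at separation $n$ interact through the average $\bar\Gamma(n)$ of $\Gamma$ over both cells, and $w(n)=|n|^{-3}-\bar\Gamma(n)=O(|n|^{-5})$. For $n_1\ge1$,
\[
\sum_{n_2}\bar\Gamma(n)=\int e^{-\lambda n_1}\frac{\cosh\lambda-1}{\lambda^3}\,d\mu=\sum_{n_2}\frac1{|n|^3}.
\]
The first equality uses the one-dimensional kernel $e^{-\lambda|x_1|}/2\lambda$. The second is Poisson summation, because the Fourier transform of $(n_1^2+x^2)^{-3/2}$ at $q$ is $2\int_{|q|}^\infty e^{-\lambda n_1}(\lambda^2-q^2)^{1/2}d\lambda$. So $w$ sums to zero along every row and column that misses the origin.

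With $s_j=1-\cos p_jn_j$ we have $\cos p_1n_1\cos p_2n_2=1-s_1-s_2+s_1s_2$, and the linear terms drop out when summed against $w$. Therefore, at $\delta=\delta_h$ and up to a constant,
\[
\frac{2\mathcal H}{gL^2}=\mathcal E(U)+\frac14\sum_{n\ne0}w(n)\lat{(\Box_n\sigma)^2},
\]
where $\Box_n\sigma_i=\sigma_i-\sigma_{i+(n_1,0)}-\sigma_{i+(0,n_2)}+\sigma_{i+n}$.

Let $n_c$ be the density of plaquettes with $\Box_{(1,1)}\sigma\ne0$, that is, of wall corners and crossings. The difference $\Box_n\sigma$ is a sum of $|n_1n_2|$ plaquette terms, so $\lat{(\Box_n\sigma)^2}\le16|n_1n_2|n_c$. The sum over $n$ is thus $O(n_c)$.

At each such plaquette, some cell has walls on both edges that meet at the center. Flip the right triangle with legs $1/3$ in that corner of the cell. These triangles are disjoint, and each flip shortens the walls by $(2-\sqrt2)/3$. Since $\Gamma$ is integrable, the nonlocal term changes by $O(n_c)$. The resulting function $U'$ satisfies
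\[
\frac{2\mathcal H}{gL^2}\ge\mathcal E(U')+(c\,\delta_h-C)\,n_c .
\]
For large $h$ the right side is at least the energy of stripes of width $h$. Equality requires $n_c=0$ and that $U=U'$ be such stripes.

For intermediate $\delta$, comparing the ground states at $\delta$ and at $\delta_h$ gives $(\delta-\delta_h)(\ell-1/h)\le0$. The same comparison at $\delta_{h+1}$ gives the other bound. $\square$

{\it Conclusions.}--- Near $T_c$, the stripe pattern, its cosine-like profile and the quadratic law for its width all follow from unrestricted minimization of the MF free energy. The argument uses little more than a quadratic minimum of the interaction on a sphere of wave vectors. It therefore also establishes, in the continuum, the power law anticipated for Coulomb frustration in Ref.~\cite{V}.

Theorems~1 and~2 concern MF theory and say nothing about thermal fluctuations. We have not computed $t_0$ or $\delta_0$, and the proof does not reach the intermediate temperatures where the wall develops a shoulder. On the lattice, defects and commensurate locking below the accuracy $t^{\gamma\delta}$ are not excluded. Exact periodicity of the ground state between the couplings $\delta_h$ also remains open.

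\begin{thebibliography}{99}
\bibitem{GLL} A.~Giuliani, J.~L.~Lebowitz, and E.~H.~Lieb, Phys. Rev. B {\bf 74}, 064420 (2006); Commun. Math. Phys. {\bf 286}, 163 (2009).
\bibitem{GS} A.~Giuliani and R.~Seiringer, arXiv:1509.00057; S.~Daneri and E.~Runa, arXiv:1702.07334.
\bibitem{DKR} S.~Daneri, A.~Kerschbaum, and E.~Runa, arXiv:1907.06419; S.~Daneri and E.~Runa, arXiv:2104.01676.
\bibitem{FG} D.~Fermi and A.~Giuliani, arXiv:2203.01249.
\bibitem{R1} D.~Reggiani, {\it Global minimality of lamellae for isotropic Ohta--Kawasaki and Yukawa energies}, arXiv:2610.08485.
\bibitem{R2} D.~Reggiani, {\it A calibration approach to lamellar minimizers of the Ohta--Kawasaki and Yukawa energies}, arXiv:2612.39434.
\bibitem{V} A.~Vindigni, N.~Saratz, O.~Portmann, D.~Pescia, and P.~Politi, Phys. Rev. B {\bf 77}, 092414 (2008), arXiv:0707.1582.
\bibitem{Portmann} O.~Portmann, A.~Vaterlaus, and D.~Pescia, Phys. Rev. Lett. {\bf 96}, 047212 (2006).
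\bibitem{Cannas} S.~A.~Cannas {\it et al.}, {\it Inverse transition in the two dimensional dipolar frustrated ferromagnet}, arXiv:1104.1737.
\bibitem{Pighin} S.~A.~Pigh\'in and S.~A.~Cannas, Phys. Rev. B {\bf 75}, 224433 (2007).
\bibitem{PM} Y.~Pomeau and P.~Manneville, J. Physique Lett. {\bf 40}, L609 (1979).
\bibitem{Modica} L.~Modica, Commun. Pure Appl. Math. {\bf 38}, 679 (1985).
\bibitem{MacIsaac} A.~B.~MacIsaac, J.~P.~Whitehead, M.~C.~Robinson, and K.~De'Bell, Phys. Rev. B {\bf 51}, 16033 (1995).
\end{thebibliography}
\end{document}
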